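\documentclass[oneside]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks,linkcolor=blue,citecolor=red]{hyperref}
\usepackage{geometry}

\newcommand{\bC}{\mathbb{C}}
\newcommand{\bQ}{\mathbb{Q}}
\newcommand{\bR}{\mathbb{R}}
\newcommand{\bZ}{\mathbb{Z}}
\newcommand{\bP}{\mathbb{P}}
\newcommand{\bK}{\mathbb{K}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\rd}{\mathrm{d}}
\DeclareMathOperator{\mld}{mld}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\age}{age}
\DeclareMathOperator{\Supp}{Supp}
\DeclareMathOperator{\Nm}{Nm}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{rem}[thm]{Remark}
\newtheorem{exmp}[thm]{Example}
\newtheorem{ques}[thm]{Question}

\begin{document}

\title{Singularities of Fano type fibrations and components of multiplicity one}
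\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the minimal log discrepancy drops by at most $d$ from the total space to the base of a Fano type fibration of relative dimension $d$. This extends a theorem of Han, Jiang and Luo on conic bundles to all relative dimensions, with a constant that is optimal up to a factor of two. It follows from a quantitative form of the Graber--Harris--Starr theorem, which we obtain by bend-and-break for local multisections.
\end{abstract}

\maketitle

\section{Introduction and main result}

When the Minimal Model Program ends with a Mori fibre space, the classification continues on the base, and one needs to know how singular the base can be. McKernan and Shokurov conjectured that the base of an $\epsilon$-lc Fano type fibration of relative dimension $d$ is $\delta$-lc for some $\delta>0$ depending only on $d$ and $\epsilon$. Birkar proved this in \cite[Theorem 1.1]{Bir23}, where he singles out the explicit description of $\delta$ as an important open problem. Explicit bounds have appeared for $d=1$ \cite{HJL22,Che22} and for toric morphisms \cite{Che23}. For $d=1$, Han, Jiang and Luo found an additive answer: if the minimal log discrepancy (mld) over a point of the base is at least $1$, then it drops by at most $\frac12$ \cite[Theorem 1.7]{HJL22}. In this note we prove an additive bound in every relative dimension.

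We work over $\bC$ in the setting of \cite[Conjecture 1.5]{HJL22}. Throughout, $\pi:X\to Z$ is a contraction of normal quasi-projective varieties of relative dimension $d\ge1$, and $B$ is an $\bR$-divisor such that $K_X+B$ is $\bR$-Cartier. We assume that, over the generic point of $Z$, the divisor $B$ is effective and $(X,B)$ is log canonical. For a point $z\in Z$ of positive codimension, $\mld(X/Z\ni z,B)$ is the infimum of the log discrepancies $a(E,X,B)$ of the prime divisors $E$ over $X$ whose image in $Z$ is $\bar z$.

For a prime divisor $P$ over $Z$, let $a(P)$ be the log canonical threshold of the pullback of $P$ over its generic point, computed on a crepant model of $(X,B)$. If $K_X+B\sim_{\bR,Z}0$, then $a(P)$ is the log discrepancy of $P$ for the generalised pair $(Z,B_Z+M_Z)$ given by the canonical bundle formula, and $\mld(Z\ni z,B_Z+M_Z)$ is the infimum of $a(P)$ over all $P$ with centre $\bar z$.

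\begin{thm}\label{thm-main}
Assume that $K_X+B\sim_{\bR,Z}0$ and that the general fibre of $\pi$ is of Fano type. Then for every point $z\in Z$ of positive codimension,
\[
\mld(Z\ni z,B_Z+M_Z)\ \ge\ \mld(X/Z\ni z,B)-d .
\]
\end{thm}

\begin{rem}
Let $\delta(d,\epsilon)$ be the best lower bound for the left side under the hypothesis $\mld(X/Z\ni z,B)\ge\epsilon$. Theorem \ref{thm-main} and Example \ref{ex-half} give
\[
\epsilon-d\ \le\ \delta(d,\epsilon)\ \le\ \epsilon-\tfrac d2\qquad\text{for }\epsilon\ge d .
\]
So $\delta(d,\epsilon)$ is asymptotic to $\epsilon$, and the largest possible drop grows linearly in $d$. Large values of $\epsilon$ do occur for effective $B$, at points $z$ of high codimension. We obtain no positive bound for $\epsilon\le d$, and we do not determine the best constant between $d/2$ and $d$.
\end{rem}

The difficulty is that the divisor computing $a(P)$ may have a large multiplicity $m$ over $P$, and its log discrepancy is then $m\cdot a(P)$. The theorem of Graber, Harris and Starr \cite{GHS03} provides a divisor of multiplicity one, but does not control its log discrepancy. We deduce Theorem \ref{thm-main} from the following quantitative version.

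\begin{thm}\label{thm-main2}
Assume that $-(K_X+B)$ is nef over $Z$ and that the smooth locus of the general fibre contains a very free rational curve. Then for every prime divisor $P$ over $Z$ there is a prime divisor $E$ over $X$ such that $\ord_E$ restricts to $\ord_P$ on $\bC(Z)$ and
\[
a(P)\ \le\ a(E,X,B)\ <\ a(P)+d .
\]
\end{thm}

The hypothesis on the fibre holds for rationally connected manifolds \cite[IV.3]{Kol96}. For singular fibres of Fano type it follows from recent preprints of Xu \cite{Xu26} and of Chen and Tseng \cite{CT26}, and this is our only use of them.

To prove Theorem \ref{thm-main2}, we take a local multisection of large degree $N$ through a divisor computing $a(P)$ and degenerate it into $N$ sections. For a degeneration that cannot break any further, a dimension count shows that the log discrepancies of the components met by these sections add up to at most $N a(P)+d(N-1)$. Several ideas here come from earlier work. Degenerating a multisection by making its branch points collide is the method of \cite{GHS03}. Li and Zhou \cite{LZ25} bound the mld of an isolated Fano cone singularity by reading it as the dimension of a space of orbifold curves and applying Mori's bend-and-break \cite{Mori79}, and we bound log discrepancies in the same way. The relation between log discrepancies and codimensions of families of arcs is that of \cite{ELM04}. Breaking off many curves at once and averaging is used in \cite{JLR25}.

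\section{Proof of the main results}

We first deduce Theorem \ref{thm-main} from Theorem \ref{thm-main2}. A rational curve in a smooth variety is \emph{very free} if the pullback of the tangent bundle is ample. By \cite[Corollary 1.2]{Xu26} and \cite[Corollary 6.2]{CT26}, the smooth locus of a klt Fano variety of positive dimension contains a very free rational curve.

Let $V$ be of Fano type. By \cite{BCHM10}, a small $\bQ$-factorialization of $V$ has an anticanonical model $V'$, which is a klt Fano variety. As $V\dashrightarrow V'$ extracts no divisors, the complement of a closed subset of codimension at least two in $V'$ is isomorphic to an open subset of $V$. A very free curve can be moved off such a closed subset \cite[II.3.7]{Kol96}, so the smooth locus of $V$ contains one as well. Theorem \ref{thm-main2} therefore applies. If $P$ has centre $\bar z$, then $E$ maps onto $\bar z$, and $a(P)>a(E,X,B)-d\ge\mld(X/Z\ni z,B)-d$. This gives Theorem \ref{thm-main}.

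Next we reduce Theorem \ref{thm-main2} to a fibration over a curve. Take a resolution $Z'\to Z$ on which $P$ appears. Take a log resolution $Y'\to X$ with a morphism $\pi':Y'\to Z'$ such that the crepant boundary $B'$, the exceptional divisors and $\pi'^*P$ together have simple normal crossing (snc) support. Let $C\subset Z'$ be a general complete intersection curve and $0\in C\cap P$. Shrink $C$ to an affine neighbourhood of $0$ with an \'etale coordinate $t$ vanishing only at $0$. Put $Y=\pi'^{-1}(C)$, write $\pi:Y\to C$ for the induced map, and set $B_Y=B'|_Y+a(P)\,\pi^*0$. Let $\Xi$ be the restriction to $Y$ of the sum of the horizontal exceptional divisors of $Y'\to X$. By Bertini's theorem and adjunction we have the following.
\begin{enumerate}
\item $Y$ is smooth. Write $\pi^*0=\sum m_jD_j$ and $D=\sum D_j$. There is a reduced horizontal divisor $H\ge\Xi$ such that $D+H$ is snc.
\item $B_Y=B^h+\sum(1-a_j)D_j$, where $B^h$ is supported on $H$, satisfies $B^h\le H$, and has negative coefficients only along $\Xi$. The divisor $-(K_Y+B_Y)$ is nef over $C$.
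\item All $a_j$ are nonnegative, and $a_j=0$ for some component, which we call $F$.
\item The general fibre of $Y\setminus\Xi\to C$ contains a very free rational curve.
\end{enumerate}
For (4) we have again moved a very free curve off a subset of codimension two. Each $D_j$ lies in a component $E$ of $\pi'^*P$ that dominates $P$, has multiplicity $m_j$, and satisfies $a(E,X,B)=m_ja(P)+a_j$. So it remains to prove:

\begin{prop}\label{prop-curve}
Under the conditions (1)--(4), there is a $j$ with $m_j=1$ and $a_j<d$.
\end{prop}

We fix some auxiliary data. For $\Theta=D$ or $\Theta=D+H$, let $T_\Theta$ be the kernel of $\rd t/t:T_Y(-\log\Theta)\to\cO_Y$. After shrinking $C$, it is a vector bundle of rank $d$ with determinant $\cO_Y(-K_Y-\Theta)$. Choose rational functions $\varphi=(\varphi_1,\dots,\varphi_d)$ that form with $t$ a transcendence basis of $\bC(Y)$. Let $L\sim K_Y+D$ be the divisor of $\rd\varphi_1\wedge\dots\wedge\rd\varphi_d\wedge\rd t/t$, viewed as a section of $\cO_Y(K_Y+D)$. Then the determinant of $\rd\varphi:T_\Theta\dashrightarrow\cO_Y^d$ has divisor $L$ for $\Theta=D$, and $L+H$ for $\Theta=D+H$.

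Choose an effective very ample divisor $G$ whose support contains $D+H$ and $\Supp L$, and such that the $\varphi_i$ are sections of $\cO_Y(G)$. Let $x_0=1,x_1,\dots,x_n$ be sections of $\cO_Y(G)$ that embed $Y$ in $\bP^n\times C$. The map $(t,\varphi)$ is \'etale on $Y\setminus G$, so there is an integer $\nu\ge1$ with
\begin{equation}\label{eq-nu}
\partial/\partial\varphi_i\in H^0\big(Y,T_{D+H}(\nu G)\big)\subset H^0\big(Y,T_{D}(\nu G)\big),\qquad 1\le i\le d .
\end{equation}

Now we describe the domains of our multisections. Fix $N\ge2$. The affine cone over the rational normal curve of degree $N$ has coordinates $u_j=u_0z^j$ for $0\le j\le N$, where $z\in\bP^1$. For $k\ge1$, let $S_k$ be its base change under $s^k=u_0-u_N$. Let $o\in S_k$ be the point over the vertex, and put
\[
t=u_N=\frac{s^kz^N}{1-z^N}.
\]
The coordinate ring of $S_k$ is free over $\bC[s,t]$ with basis $1,u_1,\dots,u_{N-1}$. The surface $S_k$ is smooth away from $o$, hence normal. Let $\Gamma_s$ be its fibre over $s$, restricted to a disc in the $t$-line. For $s\neq0$, the curve $\Gamma_s$ is an open subset of $\bP^1$, and $z=0$ is its only point over $t=0$. The curve $\Gamma_0$ is reduced and consists of the $N$ discs $z^N=1$, each with coordinate $t$. Its functions are the $N$-tuples of functions of $t$ that agree at $t=0$. Thus
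\begin{equation}\label{eq-delta}
\cO(\Gamma_0)\text{ has codimension }N-1\text{ in its normalization.}
\end{equation}

Let $f:(S_k,o)\dashrightarrow Y$ be a germ of a meromorphic map with $\pi\circ f=t$. It restricts to holomorphic maps $f_s:\Gamma_s\to Y$ for small $s\ne0$. On $\Gamma_0$ it restricts to $N$ local sections $\gamma_1,\dots,\gamma_N$ of $\pi$, which we call its \emph{sheets}. We say that $f$ is a \emph{degeneration} if
\begin{itemize}
\item $f_s(\Gamma_s)$ is disjoint from $\Xi^+:=\Xi+D-F$ for $s\neq0$, and
\item no sheet is contained in $\Supp G$.
\end{itemize}
Here $N$ is fixed and $k$ is arbitrary.

For an $\bR$-divisor $A$ supported on $G$, let $n_f(A)$ be the degree of the part of $f_s^*A$ that tends to $o$ as $s\to0$. On a resolution of $S_k$ on which $f$ is holomorphic, the divisor of $s$ is the sum of the $N$ discs and a compact effective cycle. Let $R_f$ be the pushforward of this cycle to $Y$. It is an effective $1$-cycle in the fibre over $0$, and conservation of intersection numbers gives
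\begin{equation}\label{eq-cons}
n_f(A)=A\cdot R_f+\sum_{i=1}^N\ord_0\gamma_i^*A .
\end{equation}

The proof of Proposition \ref{prop-curve} has two parts. The first is to construct one degeneration.

\begin{prop}\label{prop-exist}
For some $N$ there exists a degeneration.
\end{prop}

\begin{proof}
Let $\bK$ be the field of convergent Puiseux series in $t$, which is algebraically closed. By (4), $(Y\setminus\Xi)_{\bK}$ contains a very free curve. Hence the pairs of points joined by such a curve contain a nonempty open subset of $Y_{\bK}\times Y_{\bK}$.

By \cite[Theorem 1.1]{GHS03}, a proper morphism onto a smooth complex curve with rationally connected general fibre has a section. So $\pi$ has a local section $\sigma$. There is also a $\bK$-point $\tau$ whose centre $\tau(0)$ lies in $F\setminus\Xi^+$. Both conditions are preserved by $t$-adically small perturbations over the field of definition, and such perturbations are Zariski dense. We may therefore assume that $\sigma\not\subset\Supp G$ and that there is a very free curve $h:\bP^1\to(Y\setminus\Xi)_{\bK}$ with $h(0)=\sigma$ and $h(\infty)=\tau$. Choose $N\ge2$ such that $h$ is defined over $\bC\{\zeta\}[1/\zeta]$, where $\zeta^N=t$.

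The morphism $\pi$ is smooth at $\sigma(0)$. Let $(t,y)=(t,y_1,\dots,y_d)$ be algebraic local coordinates there. For a large integer $p$ and small $\eta\in\bC^d$, let $\iota(t,\eta)$ be the point with coordinates $(t,\,y(\sigma(t))+t^p\eta)$. We claim that $h$ extends to a curve $h_\eta:\bP^1\to Y\setminus\Xi$ defined over $\bC\{\zeta,\eta\}[1/\zeta]$, with
\[
h_\eta(0)=\iota(t,\eta),\qquad h_\eta(\infty)=\tau .
\]
Since $h$ is very free, evaluation at $0$ is smooth at $h$ on the scheme of maps sending $\infty$ to $\tau$. Take a slice through $h$ that is \'etale over the $y$-space. Near $h$ it is given by one equation $\Phi(y-y(\sigma),x)=0$ over $\bC\{\zeta\}$, where $\Phi(0,0)=0$ and $\partial_x\Phi(0,0)$ has finite order $c$ in $\zeta$. Substitute $y-y(\sigma)=\zeta^{pN}\eta$ and $x=\zeta^{pN-c}x'$, and divide by $\zeta^{pN}$. For $pN>2c$, the implicit function theorem gives a solution $x'\in\bC\{\zeta,\eta\}$. For large $p$ this solution is $\zeta$-adically as close to $h$ as we like. So it lies in the slice, and its value at $0$ lies in our chart. This proves the claim.

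Let $\lambda$ be the coordinate on $\bP^1$. An affine coordinate of $Y$ near $\sigma(0)$, composed with $h_\eta$, is a rational function of $\lambda$ with coefficients in $\bC\{\zeta,\eta\}[1/\zeta]$ whose denominator equals $1$ at $\lambda=0$. The same holds at $\lambda=\infty$ for the coordinates near $\tau(0)$. Hence, for a large integer $q$,
\begin{equation}\label{eq-near0}
h_\eta(\zeta^q\mu)=\iota\big(t,\ \eta+\mu\, g(\zeta,\eta,\mu)\big)\qquad\text{with }g\in\bC\{\zeta,\eta,\mu\}^d,
\end{equation}
and $h_\eta(1/(\zeta^q\mu'))$ is holomorphic in $(\zeta,\eta,\mu')$ near the origin.

Now take $k=N$. For $|z|<1$ put
\[
\zeta=sz(1-z^N)^{-1/N},\qquad \mu=sz^{-2q-1}.
\]
Work in the Banach algebra of Laurent series in $z$ that converge absolutely on $|z|=\frac12$, and let $\Pi$ be the projection onto the nonnegative powers. By the implicit function theorem, the equation
\[
\eta+\Pi\big(\mu\, g(\zeta,\eta,\mu)\big)=0
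\]
has a solution $\eta(s,z)$ that is holomorphic for small $s$ and $|z|<\frac12$, and vanishes at $s=0$. The function $\psi=\eta+\mu g$ has only negative powers of $z$, and it is holomorphic on $\frac14<|z|<\frac12$. So it is holomorphic on $\frac14<|z|\le\infty$. It also vanishes at $s=0$. Define
\[
f=h_{\eta}(\zeta^q\mu)\ \text{ for }|z|<\tfrac12,\qquad f=\iota(t,\psi)\ \text{ for }|z|>\tfrac14 .
\]
The two expressions agree on the overlap by \eqref{eq-near0}. They define a meromorphic map on the graph of the rational function $z$, which is a proper modification of $(S_N,o)$, and hence on $(S_N,o)$ itself. All sheets are equal to $\sigma$, because $\psi$ vanishes at $s=0$.

Let $s\neq0$. If $z\ne0$, then $t\neq0$ and $f_s(z)$ lies on one of the curves $h_\eta$, so it is not in $\Xi^+$. As $z\to0$ we have $\mu'=1/(\zeta^{2q}\mu)\to0$, so $f_s(0)=\tau(0)\notin\Xi^+$. Thus $f$ is a degeneration.
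\end{proof}

From now on $N$ is fixed. The second part is to bend and break the degeneration until the anticanonical degree of $R_f$ is bounded.

\begin{prop}\label{prop-bab}
There is a degeneration $f'$, with sheets $\gamma_1,\dots,\gamma_N$, such that
\begin{equation}\label{eq-bab}
-(K_Y+D)\cdot R_{f'}+\sum_{i=1}^N\ord_0\gamma_i^*H\ \le\ d(N-1).
\end{equation}
\end{prop}

We prepare the proof by constructing a finite-dimensional space of maps. For a map $g:\Gamma_s\to Y$ with $s\neq0$, let $Q_g$ be the monic polynomial in $t$ whose divisor is $t_*g^*G$. Choose a degeneration $f$ for which $e=n_f(G)$ is \emph{minimal}, and put $M=\nu e$. Choose $r>0$ such that $f$ is defined for $|t|\le2r$ and small $s$, and such that its sheets meet $G$ only at $t=0$ in this disc. Then $Q(s):=Q_{f_s}$ has degree $e$ and extends holomorphically to $Q(0)=t^e$.

Let $\cA$ be the Banach algebra of Laurent series in $t$ that converge absolutely on $|t|=r$, and let $\cA_+$ be the subalgebra of power series. We expand functions on $\Gamma_s$ in the basis $1,u_1,\dots,u_{N-1}$. A $d$-tuple of functions defined near $|t|=r$ then becomes an element of $\cA^{dN}$, and it lies in $\cA_+^{dN}$ exactly when it extends holomorphically over $|t|\le r$. Let $\rho(s)$ be the sum of the terms of $\varphi\circ f_s$ of degree at least $M$ in $t$. Since $Q(s)\cdot(\varphi\circ f_s)$ is holomorphic,
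\[
\varphi\circ f_s=\rho(s)+v(s)/Q(s),
\]
where $v(s)$ is a vector of polynomials of degree less than $M+e$ that depends holomorphically on $s$. Put $w(s)=(s,Q(s),v(s))$.

Consider all triples $w=(s,Q,v)$ near $w(0)$, with $Q$ monic of degree $e$ and $\deg v<M+e$. The map $(t,\varphi)$ is \'etale on $Y\setminus G$. So over a fixed thin annulus around $|t|=r$ there is a unique map $f_w$ close to $f_0$ such that
\[
\pi\circ f_w=t,\qquad \varphi\circ f_w=\rho(s)+v/Q,
\]
and it depends holomorphically on $w$. Write $\Nm$ for the norm from $\Gamma_s$ to the $t$-line. Let $\cW$ be the set of $w$ for which
\begin{equation}\label{eq-W}
Q\cdot(x_j\circ f_w)\quad\text{and}\quad Q\cdot\Nm\Big(\sum_jc_j\,x_j\circ f_w\Big)
\end{equation}
have no negative powers of $t$, for all $j$ and all $c\in\bC^{n+1}$. Laurent coefficients are holomorphic in $w$, so $\cW$ is an analytic set. The first condition makes $f_w$ extend over the whole disc. For $s\neq0$ and general $c$, the norm in \eqref{eq-W} has polar divisor $t_*f_w^*G$, so the second condition says that $Q_{f_w}$ divides $Q$. In particular, $w(s)\in\cW$.

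\begin{lem}\label{lem-lower}
For small $s\neq0$, the fibre of $\cW$ over $s$ has dimension at least $\chi:=dNM-n_f(L)$ at $w(s)$.
\end{lem}

\begin{proof}
The bundle $f_s^*T_D$ is trivial, because $\Gamma_s$ is an open Riemann surface. The graph of $f_s$ has a Stein neighbourhood in $\Gamma_s\times Y$ \cite{Siu76}, so a frame of $f_s^*T_D$ extends to sections of the pullback of $T_D$ on this neighbourhood. Composing their flows, we attach to each small $d$-tuple of functions $\xi\in\cA_+^{dN}$ a deformation $g_\xi$ of $f_s$ over $|t|\le r$ with $\pi\circ g_\xi=t$.

The map $\xi\mapsto\varphi\circ g_\xi\in\cA^{dN}$ is holomorphic. Its derivative at $0$ is multiplication by the matrix $J$ of $\rd\varphi$ in our frame. Let $\Lambda=J\cA_+^{dN}$ and $Q=Q(s)$. By \eqref{eq-nu}, the matrix $Q^\nu J^{-1}$ is holomorphic, and its determinant has $dN\nu e-n_f(L)=\chi$ zeros on $\Gamma_s$. Therefore $\Lambda$ contains $Q^\nu\cA_+^{dN}$ with codimension $\chi$.

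By Weierstrass division, the projection onto the terms of degree at least $M$ maps $Q^\nu\cA_+^{dN}$ isomorphically onto $t^M\cA_+^{dN}$. On $\Lambda$ it is thus surjective, with kernel of dimension $\chi$. By the implicit function theorem, the $\xi$ for which $\varphi\circ g_\xi$ projects to $\rho(s)$ form a manifold of dimension $\chi$. For such $\xi$ the polynomial $Q_{g_\xi}$ has degree $e$ by the argument principle, and
\[
\xi\mapsto\big(s,\ Q_{g_\xi},\ Q_{g_\xi}\cdot(\varphi\circ g_\xi-\rho(s))\big)
\]
maps this manifold holomorphically and injectively to $\cW$.
\end{proof}

Near $w(0)$ the set $\cW$ has finitely many irreducible components. For general small $s$, those through $w(s)$ contain the whole curve $w(\cdot)$. By Lemma \ref{lem-lower}, one of them, say $W$, has dimension at least $\chi+1$. Hence $W_0=W\cap\{s=0\}$ is nonempty, and at each of its points
\begin{equation}\label{eq-lower}
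\dim W_0\ \ge\ dNM-n_f(L).
\end{equation}

\begin{lem}\label{lem-nobreak}
Let $w=(0,Q,v)\in W_0$. Then $Q=t^e$, and $f_w$ is the special fibre of a degeneration $f'$ with $n_{f'}(L)=n_f(L)$.
\end{lem}

\begin{proof}
By \eqref{eq-W}, the maps $f_{w'}$ for $w'\in W$ form a meromorphic map from the family of curves over $W$ to $Y$. The locus over which its graph has fibres of positive dimension is analytic. It lies in the zero set of the universal polynomial $Q$, so it is finite over $W$. Over the smooth points of $W\setminus W_0$ the family of curves is a manifold, and there this locus has codimension at least two. Its image in $W$ is therefore a nowhere dense analytic set. Let $W^\circ$ be the complement of this image, of $W_0$, and of the singular locus of $W$. Then $W^\circ$ is connected, and $f_{w'}$ varies holomorphically over it. So $\deg f_{w'}^*A$ is constant on $W^\circ$ for each divisor $A$ supported on $G$.

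To find the constant, fix a small $s\neq0$ and approach $w(s)$ along an arc whose other points lie in $W^\circ$. As in \eqref{eq-cons}, there is a compact effective $1$-cycle $R'$ with $\deg f_{w'}^*A=n_f(A)+A\cdot R'$. Since $Q_{f_{w'}}$ divides a polynomial of degree $e$, we get $G\cdot R'\le0$, and so $R'=0$. Thus
\[
\deg f_{w'}^*A=n_f(A)\qquad\text{for all }w'\in W^\circ .
\]
Taking $A=\Xi^+$ shows that $f_{w'}$ misses $\Xi^+$. Taking $A=G$ shows that the polynomial in the triple $w'$ is exactly $Q_{f_{w'}}$.

Now take an arc through $w$ whose other points lie in $W^\circ$, and parametrize it so that $s$ is a power of the parameter. It gives a meromorphic map $f'$ on some $S_{k'}$, whose germ at $o$ is a degeneration. The number $n_{f'}(G)$ counts the roots that tend to $0$ along the arc, so it equals $\ord_0Q$. By the minimality of $e$ we have $Q=t^e$. All intersections with $G$ therefore tend to $o$, and $n_{f'}(L)=n_f(L)$.
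\end{proof}

\begin{proof}[Proof of Proposition \ref{prop-bab}]
Let $w$ be a general point of a component of $W_0$, and let $f'$ be given by Lemma \ref{lem-nobreak}. Then $W_0$ is smooth at $w$. Near $w$, the sheets $\gamma_i$ vary in holomorphic families of maps from the disc to $Y$, because indeterminacy occurs only in codimension two.

By Lemma \ref{lem-nobreak} and \eqref{eq-W}, these families meet $G$ only along $t=0$, and $\ord_0\gamma_i^*G\le e$. In particular, a local equation of any component of $D+H$ pulls back to a power of $t$ times a unit. Differentiating along a tangent vector of $W_0$ therefore gives sections of the bundles $\gamma_i^*T_{D+H}$.

Let $\Lambda_0\subset\cA^{dN}$ be the image under $\rd\varphi$ of the space of sections of $\bigoplus_i\gamma_i^*T_{D+H}$ with coefficients in $\cA_+$. By \eqref{eq-nu}, it contains $t^M$ times every $d$-tuple of functions on the normalization of $\Gamma_0$. Taking determinants, we see that these multiples have codimension $dNM-\sum_i\ord_0\gamma_i^*(L+H)$ in $\Lambda_0$. By \eqref{eq-delta},
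\[
\dim\Lambda_0/t^M\cA_+^{dN}=dNM+d(N-1)-\sum_i\ord_0\gamma_i^*(L+H).
\]
Only $v$ varies on $W_0$, and a tangent vector $\dot v$ gives the element $\dot v/t^e$ of $\Lambda_0$. All of its terms have degree less than $M$. So the tangent space of $W_0$ injects into $\Lambda_0/t^M\cA_+^{dN}$. Comparing with \eqref{eq-lower} and using $n_{f'}(L)=n_f(L)$, we obtain
\[
\sum_i\ord_0\gamma_i^*(L+H)-n_{f'}(L)\le d(N-1).
\]
By \eqref{eq-cons} and $L\sim K_Y+D$, this is \eqref{eq-bab}.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop-curve}]
Take $f'$ as in Proposition \ref{prop-bab} and write $R=R_{f'}$. Each sheet $\gamma_i$ is a section. So it meets exactly one component $D_{j(i)}$ of $D$, it does so transversally, and $m_{j(i)}=1$.

Put $A=B_Y-D=B^h-\sum a_jD_j$. The negative part of $A$ is supported on $\Xi^+$, so $n_{f'}(A)\ge0$. From \eqref{eq-cons} and $B^h\le H$ we get
\[
A\cdot R\ \ge\ \sum_ia_{j(i)}-\sum_i\ord_0\gamma_i^*H .
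\]
Since $-(K_Y+B_Y)$ is nef over $C$, we also have $A\cdot R\le-(K_Y+D)\cdot R$. Together with \eqref{eq-bab}, this yields
\[
\sum_{i=1}^Na_{j(i)}\le d(N-1).
\]
Hence $a_{j(i)}<d$ for some $i$.
\end{proof}

This completes the proofs of Theorems \ref{thm-main2} and \ref{thm-main}. For Mori fibre spaces, the result can be stated without a boundary.

\begin{cor}
Assume that $X$ is klt, $-K_X$ is ample over $Z$, and $K_Z$ is $\bQ$-Cartier. Then $\mld(Z\ni z)\ge\mld(X/Z\ni z)-d$ for every point $z$ of positive codimension.
\end{cor}

\begin{proof}
Let $B\sim_{\bQ,Z}-K_X$ be a small multiple of a general very ample divisor. Then $(X,B)$ is klt and has the same mld over $z$ as $X$. The divisor $B_Z$ is effective, and the moduli part is b-nef \cite{Amb04}. So the negativity lemma gives $\mld(Z\ni z)\ge\mld(Z\ni z,B_Z+M_Z)$, and Theorem \ref{thm-main} applies.
\end{proof}

\begin{exmp}\label{ex-half}
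Let $X=((\bP^1)^d\times\bC)/\pm1$ and $Z=\bC/\pm1$, where $-1$ changes the sign of every coordinate. The fibre over $0$ is $2F$, and $X$ has isolated singularities of type $\frac12(1,\dots,1)$. Their exceptional divisors have multiplicity one in the fibre and log discrepancy $\frac{d+1}2$. Take $B=B^h-c\,\pi^*0$, where $B^h\sim_{\bQ}-K_X$ is general with small coefficients and $c\ge\frac{d-1}2$. Then
\[
\mld(X/Z\ni0,B)=\min\left\{1+2c,\ \tfrac{d+1}2+c\right\}=\tfrac{d+1}2+c,\qquad \mld(Z\ni0,B_Z+M_Z)=\tfrac12+c .
\]
So the drop equals $d/2$, and $\mld(X/Z\ni0,B)$ takes every value $\epsilon\ge d$.

The same drop occurs without a boundary for $((\bP^1)^d\times\bC^n)/\pm1\to\bC^n/\pm1$ with $n\ge\max\{d,2\}$. Over the origin the two mlds are $\frac{n+d}2$ and $\frac n2$.
\end{exmp}

\section{Relation with ages of automorphisms}

Isotrivial families show what is at stake in the gap between $d/2$ and $d$. Let $g$ be an automorphism of order $m$ of a Fano manifold $V$ of dimension $d$. Let $X$ be the quotient of $V\times\bC$ by $(g,e^{2\pi\sqrt{-1}/m})$, fibred over $Z=\bC/\bZ_m$. Let $B=F$ be the reduced fibre over $P=0$, so that $a(P)=0$.

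At a fixed point $p$ of $g$, choose coordinates with $g^*y_i=e^{2\pi\sqrt{-1}\theta_i}y_i$ and $0\le\theta_i<1$, and put $\age_p(g)=\sum\theta_i$. The weights $(\theta_1,\dots,\theta_d,1/m)$ define a divisor $E$ of multiplicity one with $a(E,X,F)=\age_p(g)$. Conversely, a divisor of multiplicity one is centred on the image of the fixed locus. Its value on $y_i$ is congruent to $\theta_i$ modulo $\bZ$, so its log discrepancy is at least the age. The smallest value of $a(E,X,B)-a(P)$ in Theorem \ref{thm-main2} is therefore $\min_p\age_p(g)$.

For these families the theorem says that $g$ has a fixed point, where the age is automatically less than $d$. Its content is that the same bound holds when the family is not isotrivial and its singularities are not quotient singularities. A single fixed point can have age $d(1-1/m)$, so a better constant would require a good choice among the fixed points. Such a choice is possible on $\bP^d$. If $g$ is diagonal with entries $e^{2\pi\sqrt{-1}\alpha_i}$, the age at the $j$-th coordinate point is the sum over $i$ of the fractional parts of $\alpha_i-\alpha_j$. The average of these ages is at most $d/2$.

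\begin{ques}
Can $d$ be replaced by $d/2$ in Theorem \ref{thm-main}? In particular, does every automorphism of finite order of a $d$-dimensional Fano manifold have a fixed point of age at most $d/2$?
\end{ques}

For $d=1$ and mld at least one, the answer is yes by \cite[Theorem 1.7]{HJL22}.

\end{document}
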